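\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\F{\mathcal F}
\def\eps{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}

\title[Metric approximation in free spaces]{\bf The metric approximation property for Lipschitz-free spaces over subsets of Euclidean and Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B28, 46B20, 28C20, 26A16}
\keywords{Lipschitz-free spaces, metric approximation property, measures in Hilbert spaces, cylindrical functions.}

\begin{document}

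\begin{abstract}
We prove that the Lipschitz-free space over an arbitrary subset of a Euclidean space has the metric approximation property. This settles the Euclidean case of a question of Godefroy. The same holds for doubling subsets of Hilbert spaces, for subsets of complete Riemannian manifolds, and for subsets of any normed plane.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about finite rank approximations of the identity in the Lipschitz-free space over a subset of a Hilbert space. Let $M$ be a metric space with a base point $0$, and let $\Lip_0(M)$ be the space of the real Lipschitz functions that vanish at $0$, normed by the Lipschitz constant. The free space $\F(M)$ is the closed linear span in $\Lip_0(M)^*$ of the evaluations $\delta(x)$, $x\in M$. A Banach space has the $\lambda$-bounded approximation property ($\lambda$-BAP) if its identity belongs to the closure, in the strong operator topology, of the finite rank operators of norm at most $\lambda$. The $1$-BAP is called the metric approximation property (MAP).

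Godefroy \cite{God} asked whether $\F(M)$ has the MAP for every subset $M$ of a finite dimensional normed space. To our knowledge the question was open even in the Euclidean plane. We answer it for the Euclidean norm in every dimension. In fact we work in a separable Hilbert space $X$, under the following assumption.

\begin{Hypothesis}
\label{Hyp}
$0\in M\subset X$, and for every $R>0$ the set $M_R:=\{x\in M:\ \|x\|\leq R\}$ satisfies:
\begin{itemize}
\item[(i)] $M_R$ is weakly closed;
\item[(ii)] every Lipschitz map from $M_R$ to a Banach space has a Lipschitz extension to $X$.
\end{itemize}
\end{Hypothesis}

No bound on the Lipschitz constants of the extensions is required. Up to a translation, all closed subsets of $\R^n$ and all closed doubling subsets of $X$ satisfy this hypothesis. Our main result is the following.

\begin{Theorem}
\label{Th:main}
If $X$ is a separable Hilbert space and Hypothesis \ref{Hyp} holds, then $\F(M)$ has the MAP. In particular, $\F(M)$ has the MAP for every subset $M$ of a Euclidean space, and for every doubling subset $M$ of a Hilbert space.
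\end{Theorem}

Finite rank contractions of $\F(M)$ correspond to $1$-Lipschitz maps from $M$ to finite dimensional subspaces of $\F(M)$. So the task is to approximate $\delta:M\to\F(M)$ by such maps, and Theorem \ref{Th:main} is a consequence of the next statement.

\begin{Theorem}
\label{Th:intro}
Let $M$ be a bounded weakly closed subset of a separable Hilbert space $X$, and let $Z$ be a Banach space. Let $F:X\to Z$ be a Lipschitz map whose restriction to $M$ is $1$-Lipschitz. Then $F$ is the pointwise limit on $M$ of a sequence of smooth maps $G_n:X\to Z$ which have finite dimensional range and are $1$-Lipschitz on $M$.
\end{Theorem}

The natural attempt is to mollify $F$. This brings in the Lipschitz constant of $F$ outside $M$, which cannot be taken equal to $1$, since Kirszbraun's theorem fails for general targets. By extension arguments Lancien and Perneck\'a \cite{LP} obtained the BAP for all doubling spaces, with constant $C\sqrt n$ for subsets of the Euclidean space $\R^n$.

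The constant $1$ was known for sets that are either regular or very disconnected. The first group includes finite dimensional spaces \cite{GK}, their compact convex subsets and some other solid sets \cite{PS}, their closed $C^1$ submanifolds \cite{ST}, and compact groups \cite{DK}. The second group consists of the closed purely $1$-unrectifiable subsets of $\R^n$. Their free spaces are separable duals \cite{AGPP}, so that a theorem of Grothendieck improves the BAP to the MAP. Some restriction on $M$ is needed: $\F(M)$ may fail the approximation property for a compact $M$ \cite{GO}, and it may fail the BAP for a uniformly discrete $M$ \cite{OAI}.

We do not construct the maps $G_n$. As in Grothendieck's theorem we argue by duality, and we study a linear functional which is bounded by the Lipschitz constant on $M$. The tool is the device used by Da Prato and Lunardi \cite{DPL} to show that the derivative of a function of finite variation on a Hilbert space is a measure. One restricts the functional to cylindrical functions, applies the Riesz Theorem on a set that is compact for the weak topology, and returns to the norm topology, which has the same Borel sets. We apply it to the set of the secants of $M$, including the degenerate ones. In infinite dimension the weak topology is needed even when $M$ is compact, because the directions of the secants need not lie in a compact set.

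Having a measure, we can use properties that $M$ enjoys only almost everywhere. The degenerate secants determine a subspace $V_x$ at each point $x$. We show that $V_x$ is tangent to $M$ almost everywhere, and that the components orthogonal to $V_x$ cancel out. Then we mollify $F$ along tangent directions only, which does not increase the Lipschitz constant in the limit.

The idea of projecting a vector measure on its tangent spaces is taken from C\'uth, Kalenda and Kaplick\'y \cite{CKK}, who used it to prove that $\F(\R^n)$ is complemented in its bidual. Their result was extended to separable Hilbert spaces in \cite{CK}, and projection constants of subspaces enter that problem in \cite{BGL} as they enter ours. Our Lemma \ref{Le:tangent} is close to the description by difference quotients of the tangent bundle of a measure in $\R^n$ given in \cite{AAB}; we prove it directly.

Section \ref{Sect:ex} contains the applications. We obtain the MAP also for all subsets of complete Riemannian manifolds. For an arbitrary norm on $\R^n$, $n\geq 2$, we obtain the $\sqrt{n-1}$-BAP for all subsets, which answers Godefroy's question for every norm in the plane. We do not settle the question for non Euclidean norms in dimension $n\geq 3$. We show that Theorem \ref{Th:intro} fails for each such norm, so that a positive answer could not follow from a smooth approximation theorem of this kind.

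\section{Notation and preliminaries}

\subsection{General notation}

All spaces are real. From now on $X$ is a separable Banach space with norm $\|\cdot\|$, which carries a scalar product $\langle\cdot,\cdot\rangle$ inducing an equivalent norm. This covers both Hilbert spaces and finite dimensional normed spaces. Distances, Lipschitz constants and operator norms always refer to $\|\cdot\|$. We fix $\kappa\geq 1$ such that all orthogonal projections have norm at most $\kappa$.

We fix an orthonormal basis $(e_j)$, and we call $P_m$ the orthogonal projection on $X_m:=\operatorname{span}\{e_j:\ j\leq m\}$. If $X$ is finite dimensional, $P_m=I$ for large $m$. The closed unit ball of a Banach space $Y$ is $B_Y$, and $d_M(x)$ is the distance from $x$ to $M$.

Bounded weakly closed subsets of $X$ are compact and metrizable in the weak topology. Since $X$ is separable, the weak and the norm topology generate the same Borel sets.

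\subsection{Differentiable and cylindrical maps}

For a Banach space $Y$, we write $C^1_b(X,Y)$ for the space of the bounded Lipschitz maps $X\to Y$ of class $C^1$ in the Fr\'echet sense. We denote by $\mathcal C(X,Y)$ the subspace of the cylindrical maps with finite dimensional range,
$$G(x)=\sum_{i=1}^k\varphi_i(P_mx)\,y_i,\qquad k,m\in\N,\quad \varphi_i\in C^\infty_b(X_m),\quad y_i\in Y .$$

\begin{Lemma}
\label{Le:approx}
Let $Y$ be a separable Banach space.
\begin{itemize}
\item[(i)] Each bounded Lipschitz map $h:X\to Y$ is the pointwise limit of maps $h_m\in C^1_b(X,Y)$ with $\|h_m\|_\infty\leq\|h\|_\infty$ and $\Lip(h_m)\leq\kappa\Lip(h)$.
\item[(ii)] $C^1_b(X,Y)$ is dense in $L^1(\sigma;Y)$ for each finite Borel measure $\sigma$ on $X$.
\item[(iii)] Let $G\in C^1_b(X,Y)$, $m\in\N$, and let $A\subset X$ be bounded. There is a sequence in $\mathcal C(X,Y)$ that converges to $G\circ P_m$ uniformly on $A$, together with the first derivatives.
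\end{itemize}
\end{Lemma}
\begin{proof}
For (i) take $h_m(x):=\int_{X_m}h(P_mx+y)\rho_m(y)\,dy$, where $\rho_m$ is a smooth probability density on $X_m$ supported in $\{\|y\|\leq 1/m\}$. Statement (ii) follows from (i), because bounded Lipschitz maps are dense in $L^1(\sigma;Y)$.

For (iii), multiply $G|_{X_m}$ by a smooth compactly supported function equal to $1$ near $\overline{P_m(A)}$, and call $g$ the product. The mollifications $\int\rho(\cdot-y)g(y)\,dy$ converge to $g$ in the $C^1$ norm on $X_m$. Each of them is the $C^1$ limit of its Riemann sums, which are finite sums of smooth compactly supported functions times vectors of $Y$.
\end{proof}

\subsection{Tangent subspaces}

For a finite dimensional subspace $W\subset X$, let $p(W)$ be the infimum of the norms of the linear projections of $X$ onto $W$.

\begin{Definition}
A finite dimensional subspace $W$ is {\em tangent} to $M\subset X$ if there are $x\in M$ and $r_k\to0^+$ such that $d_M(x+r_kw)/r_k\to0$ for every $w\in W$. We set
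$$\lambda(M):=\max\big\{1,\ \sup\{p(W):\ W\mbox{ is tangent to }M\}\big\}.$$
\end{Definition}

Clearly $\lambda(M')\leq\lambda(M)\leq\kappa$ for $M'\subset M$. In particular $\lambda(M)=1$ if $X$ is a Hilbert space.

\subsection{Free spaces and Lipschitz extensions}

The map $\delta:M\to\F(M)$ is an isometry. Each Lipschitz map $G$ from $M$ to a Banach space, with $G(0)=0$, may be written as $G=\widehat G\circ\delta$ for a unique bounded linear operator $\widehat G$ on $\F(M)$, and $\|\widehat G\|=\Lip(G)$. Up to isometry, $\F(M)$ is unchanged if we move the base point or complete $M$. See \cite{God,GK}.

The next lemma reduces matters to bounded sets. Radial cutoffs of this kind are standard, see e.g.\ \cite{Kal}.

\begin{Lemma}
\label{Le:cutoff}
Let $(M,\varrho)$ be a metric space with base point $0$, let $M_R$ be its closed ball with center $0$ and radius $R$, and let $\lambda\geq1$. Assume that for all $R,\eps>0$ the restriction of $\delta$ to $M_R$ is the pointwise limit of a sequence of $(\lambda+\eps)$-Lipschitz maps $G_n:M_R\to\F(M)$ with finite dimensional range. Then $\F(M)$ has the $\lambda$-BAP.
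\end{Lemma}
\begin{proof}
Write $|x|:=\varrho(x,0)$. Fix $t>1$ and $R:=t^2$. Let $\chi(x):=1$ for $|x|\leq t$, and $\chi(x):=(2-\log|x|/\log t)^+$ for $|x|>t$. If $0<|x|\leq|y|$ we have
$$\|\chi(x)\delta(x)-\chi(y)\delta(y)\|\leq\varrho(x,y)+\frac{|x|\log(|y|/|x|)}{\log t}\leq\Big(1+\frac1{\log t}\Big)\varrho(x,y),$$
and the final bound is obvious for $x=0$. So $x\mapsto\chi(x)\delta(x)$ induces an operator $S:\F(M)\to\F(M_R)$ with $\|S\|\leq1+1/\log t$.

Subtracting $G_n(0)$, we may assume that $G_n(0)=0$. The operators $\widehat G_nS$ have finite rank and norm at most $(\lambda+\eps)(1+1/\log t)$, and $\widehat G_nS\delta(x)\to\delta(x)$ for $|x|\leq t$. We rescale them to have norm at most $\lambda$, and we let $\eps\to0$, $t\to\infty$. Since the evaluations span a dense subspace, the statement follows.
\end{proof}

A metric space is doubling if there is $D$ such that each ball is covered by $D$ balls of half its radius. All subsets of finite dimensional normed spaces are doubling. We shall use the following theorem of Lee and Naor \cite{LN}; its finite dimensional case is in \cite{JLS}.

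\begin{Theorem}
\label{Th:LN}
If $A$ is a doubling subset of a metric space $Y$, every Lipschitz map from $A$ to a Banach space has a Lipschitz extension to $Y$.
\end{Theorem}

\section{Approximation of Lipschitz maps}

In this section $M\subset X$ is nonempty, bounded and weakly closed, $Z$ is a Banach space, and $\lambda:=\lambda(M)$. We also fix a scale $s>0$, which is needed only for the application to manifolds. For $G\in C^1_b(X,Z)$, let $N(G)$ be the least $N\geq0$ such that
$$\|DG(x)\|\leq N,\qquad \|G(x)-G(y)\|\leq N\|x-y\|,\qquad x,y\in M,\ \|x-y\|\leq s .$$

\begin{Theorem}
\label{Th:approx}
Let $F:X\to Z$ be a Lipschitz map such that
\begin{equation}
\label{short}
\|F(x)-F(y)\|\leq\|x-y\|,\qquad x,y\in M,\ \|x-y\|\leq s .
\end{equation}
Then there are $G_n\in\mathcal C(X,Z)$ such that $N(G_n)\leq\lambda$ and $G_n(x)\to F(x)$ for every $x\in M$.
\end{Theorem}

Theorem \ref{Th:intro} is the case where $X$ is a Hilbert space and $s\geq\operatorname{diam}M$.

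We may assume that $Z$ is separable, replacing it by the closed span of $F(X)$. We may also assume that $F$ is bounded, multiplying it by a Lipschitz function with bounded support which equals $1$ on $M$.

We call {\em admissible} a functional of the form
\begin{equation}
\label{u}
u(G)=\sum_{i=1}^k\zeta_i(G(x_i)),\qquad x_i\in M,\ \zeta_i\in Z^*,
\end{equation}
such that $|u(G)|\leq N(G)$ for every $G\in\mathcal C(X,Z)$. The main point is to prove that $|u(F)|\leq\lambda$. In the next two subsections an admissible $u$ is fixed.

\subsection{Representation through a measure}

We set
$$\Sigma:=\{(\zeta,x,v,\ell)\in B_{Z^*}\times M\times B_X\times[0,s]:\ x+\ell v\in M\},$$
with the weak$^*$ topology on $B_{Z^*}$ and the weak topology on $M$ and on $B_X$. Since $M$ is weakly closed, $\Sigma$ is compact and metrizable. We split it into $\Sigma_0:=\{\ell=0\}$ and $\Sigma_+:=\{\ell>0\}$. For $G\in C^1_b(X,Z)$ we define a function on $\Sigma$ by
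$$\Delta G(\zeta,x,v,\ell):=\int_0^1\zeta\big(DG(x+t\ell v)v\big)\,dt=
\begin{cases}
\zeta\big(G(x+\ell v)-G(x)\big)/\ell&\mbox{on }\Sigma_+,\\
\zeta\big(DG(x)v\big)&\mbox{on }\Sigma_0 .
\end{cases}$$
Then $\sup_\Sigma|\Delta G|=N(G)\leq\Lip(G)$. The proof of the next proposition follows the scheme of \cite{DPL}.

\begin{Proposition}
\label{Pr:rep}
There is a nonnegative Borel measure $\omega$ on $\Sigma$ such that $\omega(\Sigma)\leq1$ and
\begin{equation}
\label{rep}
u(G)=\int_\Sigma\Delta G\,d\omega,\qquad G\in C^1_b(X,Z).
\end{equation}
\end{Proposition}
\begin{proof}
If $G\in\mathcal C(X,Z)$, then $\Delta G$ depends continuously on $P_mx$, $P_mv$, $\ell$ and finitely many values of $\zeta$, for some $m$. So $\Delta G\in C(\Sigma)$. By admissibility, $\Delta G\mapsto u(G)$ is a well defined functional of norm at most $1$ on a subspace of $C(\Sigma)$. The Hahn--Banach and Riesz Theorems represent it by a real measure $\nu$ with $|\nu|(\Sigma)\leq1$. Let $\omega$ be the sum of $\nu^+$ and of the image of $\nu^-$ under $\zeta\mapsto-\zeta$. Since $\Delta G$ is odd in $\zeta$, \eqref{rep} holds for $G\in\mathcal C(X,Z)$.

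Let now $G\in C^1_b(X,Z)$. By Lemma \ref{Le:approx}(iii), applied to the convex hull of $M$, formula \eqref{rep} holds for $G\circ P_m$. As $m\to\infty$ we have $G(P_mx)\to G(x)$ and $DG(P_mx)P_mv\to DG(x)v$ for all $x,v\in X$, and $|\Delta(G\circ P_m)|\leq\kappa\Lip(G)$. Dominated convergence gives \eqref{rep}.
\end{proof}

\subsection{The tangent spaces of the measure}

Let $\sigma$ be the image of $\omega|_{\Sigma_0}$ under the projection on the variable $x$. It is a finite measure on $M$, Borel for the norm topology too. We disintegrate $\omega|_{\Sigma_0}=\int\omega_x\,\sigma(dx)$, where $(\omega_x)_{x\in M}$ is a Borel family of probability measures on $B_{Z^*}\times B_X$. For $z\in Z$ and $x\in M$ we set
$$K_z(x):=\int\zeta(z)\,v\;\omega_x(d\zeta,dv)\in X .$$
The vector $K_z(x)$ is Borel in $x$ and linear in $z$, and $\|K_z(x)\|\leq\|z\|$. Let $V_x$ be the closure of the subspace $\{K_z(x):\ z\in Z\}$, and let $\pi_x$ be the orthogonal projection on $V_x$.

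We fix a dense sequence $(z_i)$ in $Z$, and we call $\pi_{n,x}$ the orthogonal projection on
$$W_n(x):=\operatorname{span}\{K_{z_1}(x),\dots,K_{z_n}(x)\}.$$
By the Gram--Schmidt procedure $(x,v)\mapsto\pi_{n,x}v$ is a Borel map. So is its pointwise limit $(x,v)\mapsto\pi_xv$.

\begin{Lemma}
\label{Le:normal}
For every $x\in M$ and every bounded linear operator $T:X\to Z$,
$$\int\zeta\big(T(v-\pi_xv)\big)\,\omega_x(d\zeta,dv)=0 .$$
\end{Lemma}
\begin{proof}
If $T$ is replaced by $TP_m$ the integral equals $\sum_{j\leq m}\langle(I-\pi_x)K_{Te_j}(x),e_j\rangle$, which vanishes because $K_{Te_j}(x)\in V_x$. We let $m\to\infty$ by dominated convergence.
\end{proof}

\begin{Lemma}
\label{Le:tangent}
For every $z\in Z$,
\begin{equation}
\label{tangent}
\lim_{r\to0^+}\frac1r\int_Md_M\big(x+rK_z(x)\big)\,\sigma(dx)=0 .
\end{equation}
Moreover, for $\sigma$-a.e.\ $x$ all the finite dimensional subspaces of $V_x$ are tangent to $M$.
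\end{Lemma}
\begin{proof}
Call {\em null sequence} a sequence $(h_k)\subset C^1_b(X,\R)$ with $\|h_k\|_\infty\to0$ and $\sup_k\Lip(h_k)<\infty$. We claim that for every null sequence and every Borel set $A\subset M$,
\begin{equation}
\label{null}
\lim_{k\to\infty}\int_ADh_k(x)K_z(x)\,\sigma(dx)=0 .
\end{equation}
Indeed, \eqref{rep} with $G=h_kz$ gives
$$\int_MDh_k\,K_z\,d\sigma=u(h_kz)-\int_{\Sigma_+}\zeta(z)\,\frac{h_k(x+\ell v)-h_k(x)}{\ell}\,d\omega ,$$
and the right hand side tends to $0$ by dominated convergence. If $\chi\in C^1_b(X,\R)$ then $(\chi h_k)$ is a null sequence too, so that
$$\int_M\chi\,Dh_k\,K_z\,d\sigma=\int_MD(\chi h_k)K_z\,d\sigma-\int_Mh_k\,D\chi\,K_z\,d\sigma\to0 .$$
The functions $Dh_k\,K_z$ are uniformly bounded. So \eqref{null} follows approximating the characteristic function of $A$ in $L^1(\sigma)$, by Lemma \ref{Le:approx}(ii).

Now fix $w\in X$ and $r_k\to0^+$, and set $g_k:=\min\{d_M,r_k\|w\|\}$. For $x\in M$ we have $g_k(x)=0$ and $g_k(x+r_kw)=d_M(x+r_kw)$. By Lemma \ref{Le:approx}(i) there are $\widetilde g_k\in C^1_b(X,\R)$ such that $\|\widetilde g_k\|_\infty\leq r_k\|w\|$, $\Lip(\widetilde g_k)\leq\kappa$ and
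$$\int_M\big(|\widetilde g_k-g_k|(x)+|\widetilde g_k-g_k|(x+r_kw)\big)\,\sigma(dx)\leq r_k^2 .$$
The functions $h_k(x):=\int_0^1\widetilde g_k(x+tr_kw)\,dt$ form a null sequence, with $\Lip(h_k)\leq\kappa$ and
$Dh_k(x)w=(\widetilde g_k(x+r_kw)-\widetilde g_k(x))/r_k$. Therefore
$$\frac1{r_k}\int_Ad_M(x+r_kw)\,d\sigma\leq r_k+\int_ADh_k\,w\,d\sigma\leq r_k+\int_ADh_k\,K_z\,d\sigma+\kappa\int_A\|K_z-w\|\,d\sigma .$$
Let $S:M\to X$ be a simple Borel function. We apply this inequality on each set $A=\{S=w\}$ and we sum. Using \eqref{null} and the fact that $d_M$ is $1$-Lipschitz, we get
$$\limsup_{k\to\infty}\frac1{r_k}\int_Md_M(x+r_kK_z(x))\,d\sigma\leq(1+\kappa)\|K_z-S\|_{L^1(\sigma;X)} .$$
Since $S$ and $(r_k)$ are arbitrary, \eqref{tangent} follows.

By a diagonal argument there is a sequence $r_k\to0^+$ such that, for $\sigma$-a.e.\ $x$, we have $d_M(x+r_kw)/r_k\to0$ for all the vectors $w=K_{z_i}(x)$, $i\in\N$. These vectors are dense in $V_x$, and the functions $w\mapsto d_M(x+r_kw)/r_k$ are $1$-Lipschitz. Hence the convergence holds for every $w\in V_x$.
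\end{proof}

\begin{Lemma}
\label{Le:proj}
For every $\eps>0$ there are $n\in\N$ and bounded Borel maps $\xi_1,\dots,\xi_n:M\to X^*$ such that the operators $Q_xv:=\sum_{i=1}^n\xi_i(x)(v)K_{z_i}(x)$ satisfy
\begin{equation}
\label{Q}
\sup_{x\in M}\|Q_x\|\leq\lambda+\eps,\qquad\int_{\Sigma_0}\|(I-Q_x)\pi_xv\|\,d\omega\leq(1+\kappa)\eps .
\end{equation}
\end{Lemma}
\begin{proof}
By Lemma \ref{Le:tangent}, for $\sigma$-a.e.\ $x$ and for every $n$ there is a projection $Q$ onto $W_n(x)$ with $\|Q\|<\lambda+\eps$. It satisfies $\|(I-Q)\pi_xv\|\leq(1+\lambda+\eps)\|\pi_xv-\pi_{n,x}v\|$. So, if $n$ is large enough (depending on $x$),
\begin{equation}
\label{strict}
\|Q\|<\lambda+\eps,\qquad\int\|(I-Q)\pi_xv\|\,d\omega_x<\eps .
\end{equation}
We may write $Qv=\sum_{i\leq n}\xi_i(v)K_{z_i}(x)$ with $\xi_i\in X^*$. Both strict inequalities survive a small perturbation of the $\xi_i$, so we may take them in a fixed countable dense subset of $X^*$. The perturbed operator need not be a projection.

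Enumerate the finite sequences of elements of this countable set. For each of them, the set of the points $x$ where the corresponding operator satisfies \eqref{strict} is Borel. Finitely many of these sets cover $M$ up to a Borel set $E$ with $\sigma(E)\leq\eps$. At $x\notin E$ we use the first sequence that works, completed by zeros to a common length $n$. At $x\in E$ we take all $\xi_i(x)=0$. Since $\|\pi_xv\|\leq\kappa$, \eqref{Q} follows.
\end{proof}

\subsection{Proof of Theorem \ref{Th:approx}}

\noindent{\em First step: $|u(F)|\leq\lambda$ for every admissible $u$.}

Set $C:=\kappa\Lip(F)$. By Lemma \ref{Le:approx}(i) there are uniformly bounded $C$-Lipschitz maps $F_m\in C^1_b(X,Z)$ that converge pointwise to $F$.

Fix $\eps>0$, and let $n$, $\xi_i$, $Q_x$ be given by Lemma \ref{Le:proj}. We use the Euclidean norm $|\cdot|$ in $\R^n$. We define operators $K(x):\R^n\to X$ and vectors $b(x,v)\in\R^n$ by
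$$K(x)a:=\sum_{i=1}^na_iK_{z_i}(x),\qquad b(x,v):=(\xi_1(x)(v),\dots,\xi_n(x)(v)).$$
Then $Q_xv=K(x)b(x,v)$, and there is $B$ such that $|b(x,v)|\leq B$ on $M\times B_X$. We fix a smooth probability density $\rho$ supported in the unit ball of $\R^n$.

Only now we fix $\eta>0$. By Lemma \ref{Le:approx}(ii) there is $H\in C^1_b(X,\mathcal L(\R^n,X))$ such that $\int_M\|H-K\|\,d\sigma\leq\eta$. For $r>0$ such that $r\Lip(H)\leq1$ and $r\|H\|_\infty<s/4$ we set
$$G_{r,m}(x):=\int_{\R^n}F_m(x+rH(x)a)\rho(a)\,da,\qquad T_{r,m}(x):=\int_{\R^n}DF_m(x+rH(x)a)\rho(a)\,da .$$
Then $G_{r,m}\in C^1_b(X,Z)$, and
\begin{equation}
\label{DG}
\|T_{r,m}(x)\|\leq C,\qquad\|DG_{r,m}(x)-T_{r,m}(x)\|\leq Cr\Lip(H),\qquad x\in X .
\end{equation}
We insert $G_{r,m}$ in \eqref{rep}, and we let first $m\to\infty$ and then $r\to0$. In this iterated limit $G_{r,m}\to F$ pointwise, so that $u(G_{r,m})\to u(F)$. Since $\Lip(G_{r,m})\leq2C$, dominated convergence and \eqref{short} give
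\begin{equation}
\label{plus}
\lim_{r\to0}\lim_{m\to\infty}\Big|\int_{\Sigma_+}\Delta G_{r,m}\,d\omega\Big|=\Big|\int_{\Sigma_+}\frac{\zeta(F(x+\ell v)-F(x))}{\ell}\,d\omega\Big|\leq\omega(\Sigma_+).
\end{equation}

On $\Sigma_0$ we replace $DG_{r,m}$ by $T_{r,m}$ using \eqref{DG}, and we write, with $b=b(x,v)$,
$$v=H(x)b+(K(x)-H(x))b+(I-Q_x)\pi_xv+(I-Q_x)(v-\pi_xv).$$
The last term gives no contribution, by Lemma \ref{Le:normal} applied at each $x$ to $T=T_{r,m}(x)(I-Q_x)$. By the choice of $H$ and by \eqref{Q} we obtain
\begin{equation}
\label{zero}
\Big|\int_{\Sigma_0}\Delta G_{r,m}\,d\omega\Big|\leq\int_{\Sigma_0}\|T_{r,m}(x)H(x)b\|\,d\omega+CB\eta+C(1+\kappa)\eps+Cr\Lip(H).
\end{equation}
An integration by parts in the variable $a$ shows that
$$T_{r,m}(x)H(x)b=-\frac1r\int_{\R^n}F_m(x+rH(x)a)\,\partial_b\rho(a)\,da .$$
As $m\to\infty$ this converges boundedly to
$$J_r(x,b):=-\frac1r\int_{\R^n}F(x+rH(x)a)\,\partial_b\rho(a)\,da .$$

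To estimate $J_r(x,b)$, fix $x\in M$ and $\zeta\in B_{Z^*}$. By \eqref{short}, $\zeta\circ F$ is $1$-Lipschitz on $M':=\{y\in M:\ \|y-x\|\leq s/2\}$. Being real valued, it coincides on $M'$ with a $1$-Lipschitz function $f:X\to\R$. If $\|y-x\|<s/4$ then $d_{M'}(y)=d_M(y)$, and therefore
$$|\zeta(F(y))-f(y)|\leq(C+1)\,d_M(y).$$
This applies to $y=x+rH(x)a$ for $|a|\leq1$. On the other hand, writing $\partial_b\rho$ as a limit of difference quotients and moving them to $f$, we find
$$\Big|\frac1r\int_{\R^n}f(x+rH(x)a)\,\partial_b\rho(a)\,da\Big|\leq\|H(x)b\| .$$
Taking the supremum over $\zeta$ we get
$$\|J_r(x,b)\|\leq\|H(x)b\|+(C+1)B\int_{\R^n}\frac{d_M(x+rH(x)a)}{r}\,|\nabla\rho(a)|\,da .$$
We replace $H$ by $K$ in both terms, and we recall that $\|K(x)b\|=\|Q_xv\|\leq\lambda+\eps$. With $B':=B+(C+1)B\|\nabla\rho\|_{L^1}$ this gives
$$\|J_r(x,b)\|\leq\lambda+\eps+B'\|H(x)-K(x)\|+(C+1)B\int_{\R^n}\frac{d_M(x+rK(x)a)}{r}\,|\nabla\rho(a)|\,da .$$
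For each $a$ we have $K(x)a=K_z(x)$ with $z=\sum_ia_iz_i$, and $d_M(x+rK(x)a)/r\leq\|z\|$. By \eqref{tangent}, Fubini's Theorem and dominated convergence, the $\sigma$-integral of the last term vanishes as $r\to0$. Hence
\begin{equation}
\label{J}
\limsup_{r\to0}\int_{\Sigma_0}\|J_r(x,b(x,v))\|\,d\omega\leq(\lambda+\eps)\,\omega(\Sigma_0)+B'\eta .
\end{equation}
Since $\lambda\geq1$ and $\omega(\Sigma)\leq1$, estimates \eqref{plus}, \eqref{zero} and \eqref{J} yield
$$|u(F)|\leq\lambda+\eps+C(1+\kappa)\eps+(CB+B')\eta .$$
The constants $B$, $B'$ do not depend on $\eta$, and $C$ depends neither on $\eta$ nor on $\eps$. Letting $\eta\to0$ and then $\eps\to0$ we obtain $|u(F)|\leq\lambda$.

\vspace{3mm}
\noindent{\em Second step: separation.}

The continuous linear functionals on $Z^M$, endowed with the product of the norm topologies, are those of the form \eqref{u}. The set
$$\mathcal K:=\{G|_M:\ G\in\mathcal C(X,Z),\ N(G)\leq\lambda\}$$
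is convex and symmetric. If $F|_M$ were not in its closure, the Hahn--Banach Theorem would give $u$ of the form \eqref{u} with $\sup_{\mathcal K}|u|\leq\lambda<u(F)$. Such $u$ is admissible by homogeneity, contradicting the first step.

Let $(y_j)$ be norm dense in $M$. We may thus choose $G_n\in\mathcal C(X,Z)$ such that $N(G_n)\leq\lambda$ and $\|G_n(y_j)-F(y_j)\|\leq1/n$ for $j\leq n$. The maps $G_n$ are equicontinuous on $M$, so they converge to $F$ at every point of $M$. \qed

\section{Approximation properties of free spaces}

We now allow unbounded sets. The following theorem contains the first statement of Theorem \ref{Th:main}, because $\lambda(M)=1$ in a Hilbert space.

\begin{Theorem}
\label{Th:BAP}
If Hypothesis \ref{Hyp} holds, $\F(M)$ has the $\lambda(M)$-BAP.
\end{Theorem}
\begin{proof}
Fix $R>0$, and let $F:X\to\F(M)$ be a Lipschitz extension of $\delta|_{M_R}$. We apply Theorem \ref{Th:approx} to the set $M_R$, with $s=2R$. Since $\lambda(M_R)\leq\lambda(M)$, we find that $\delta|_{M_R}$ is a pointwise limit of $\lambda(M)$-Lipschitz maps with finite dimensional range. Lemma \ref{Le:cutoff} concludes the proof.
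\end{proof}

\section{Examples}
\label{Sect:ex}

\subsection{Subsets of Euclidean and Hilbert spaces}
\label{sub:doubling}

Let $M$ be a nonempty doubling subset of $X$. We may assume that $M$ is closed and contains $0$. The sets $M_R$ are complete and totally bounded, hence compact, and hence weakly closed. By Theorem \ref{Th:LN}, Hypothesis \ref{Hyp} holds. A doubling subset of any Hilbert space lies in a separable subspace, so the proof of Theorem \ref{Th:main} is complete.

Hypothesis \ref{Hyp} also covers sets whose balls are not compact. Let $M\ni0$ be weakly closed and uniformly discrete, say $\|x-y\|\geq\theta>0$ for distinct $x,y\in M$. A Lipschitz map $f$ on $M_R$ is bounded, and
$$x\mapsto\sum_{y\in M_R}\big(1-2\|x-y\|/\theta\big)^+f(y)$$
is a Lipschitz extension of it. We get the following statement, in contrast with the example of \cite{OAI}.

\begin{Corollary}
If $M$ is a weakly closed, uniformly discrete subset of a separable Hilbert space, then $\F(M)$ has the MAP.
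\end{Corollary}

\subsection{Subsets of Riemannian manifolds}

\begin{Theorem}
Let $M$ be any subset of a smooth, connected, complete, finite dimensional Riemannian manifold, endowed with the restriction of the geodesic distance $\varrho$. Then $\F(M)$ has the MAP.
\end{Theorem}
\begin{proof}
We may assume that $M$ is closed, so that its closed balls $M_R$ are compact. By Nash's theorem \cite{Nash} the manifold is a smooth submanifold of a Euclidean space $X$, with the induced Riemannian metric. Then $\|x-y\|\leq\varrho(x,y)$. Given $R,\eps>0$, by compactness there is $s>0$ such that
$$\varrho(x,y)\leq(1+\eps)\|x-y\|,\qquad x,y\in M_R,\ \|x-y\|\leq s .$$
In particular $\delta:M_R\to\F(M)$ is Lipschitz for the Euclidean distance, and it extends to a Lipschitz map $F$ on $X$ by Theorem \ref{Th:LN}.

Theorem \ref{Th:approx}, applied to $F/(1+\eps)$ on $M_R$, gives maps $G_n$ with finite dimensional range that converge to $\delta$ pointwise on $M_R$ and satisfy
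$$\|G_n(x)-G_n(y)\|\leq(1+\eps)\|x-y\|\leq(1+\eps)\varrho(x,y),\qquad x,y\in M_R,\ \|x-y\|\leq s .$$
By equicontinuity the convergence is uniform. So for large $n$ we have $\|G_n-\delta\|\leq\eps s/2$ on $M_R$, and then $\|G_n(x)-G_n(y)\|\leq\varrho(x,y)+\eps s\leq(1+\eps)\varrho(x,y)$ also when $\|x-y\|>s$. We conclude by Lemma \ref{Le:cutoff}.
\end{proof}

\subsection{Non Euclidean norms}

\begin{Corollary}
Let $M$ be a subset of a normed space $X$ of dimension $n\geq2$. Then $\F(M)$ has the $\sqrt{n-1}$-BAP. It has the MAP if $n=2$, or if the Assouad dimension of $M$ is less than $2$.
\end{Corollary}
\begin{proof}
By \S\ref{sub:doubling} and Theorem \ref{Th:BAP} it is enough to estimate $\lambda(M)$. We have $p(X)=1$, and $p(W)\leq\sqrt{\dim W}$ for every subspace $W$ by the Kadec--Snobar theorem \cite{KS}. So $\lambda(M)\leq\sqrt{n-1}$.

Assume that a subspace of dimension $k$ is tangent to $M$ at $x$. There is $c>0$ such that, for each $\tau\in(0,1)$, some ball with center $x$ and radius $2r$ contains at least $c\tau^{-k}$ points of $M$ at mutual distance at least $\tau r$. Thus the Assouad dimension of $M$ is at least $k$. If it is less than $2$ then $k\leq1$, and $\lambda(M)=1$.
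\end{proof}

Our last result shows that projection constants cannot be removed from Theorem \ref{Th:approx}, even if no bound on $DG_n$ is asked for.

\begin{Proposition}
Let $X$ be finite dimensional, let $W\neq\{0\}$ be a subspace, and let $0<\eps<1/2$. There are a compact set $M\subset X$ and a Lipschitz map $F:X\to W$, with $\Lip(F|_M)\leq(1-2\eps)^{-1}$, having the following property. If $C^1$ maps $G_n:X\to W$ are $L$-Lipschitz on $M$ and converge to $F$ pointwise on $M$, then $L\geq p(W)$.
\end{Proposition}
\begin{proof}
Let $E\subset W$ be compact and nowhere dense in $W$, with positive Lebesgue measure $|E|$ in $W$. Choose distinct points $c_j\in W\setminus E$ with $d_E(c_j)\to0$, and unit vectors $v_j\in X$, in such a way that each pair $(x,v)$ with $x\in E$, $\|v\|=1$ is a cluster point of $(c_j,v_j)$. The set $M':=E\cup\{c_j:\ j\in\N\}$ is compact. Let $t_j>0$ be the distance from $c_j$ to $M'\setminus\{c_j\}$, so that $t_j\to0$, and set
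$$c_j':=c_j+\eps t_jv_j,\qquad M:=M'\cup\{c_j':\ j\in\N\}.$$
Define $F(x):=x$ on $M'$ and $F(c_j'):=c_j$. If $F(x)\neq F(y)$, both $\|x-F(x)\|$ and $\|y-F(y)\|$ are at most $\eps\|F(x)-F(y)\|$. So $\Lip(F|_M)\leq(1-2\eps)^{-1}$. We extend $F$ to $X$ coordinate by coordinate.

Let $G_n$ be as in the statement. The difference quotients between $c_j$ and $c_j'$ show that $\|DG_n(x)\|\leq L$ for $x\in E$. Hence the operators $A_n:=|E|^{-1}\int_EDG_n(x)\,dx:X\to W$ have norm at most $L$.

The maps $x\mapsto G_n(x)-x$ are equi-Lipschitz on $E$ and tend to $0$ uniformly there. Extending and truncating their coordinates, we get equi-Lipschitz maps $g_n:W\to W$ that tend to $0$ uniformly. Then $Dg_n\to0$ in the weak$^*$ topology of $L^\infty$, and $Dg_n=DG_n|_W-I$ almost everywhere in $E$. It follows that $A_n|_W\to I$. Any cluster point of $(A_n)$ is a projection onto $W$ of norm at most $L$.
\end{proof}

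\begin{Remark}
{\em For a finite dimensional $X$, the best constant in Theorem \ref{Th:approx} that works for all $M$ and $Z$ is therefore $\sup_Wp(W)$. By Kakutani's theorem \cite{Kak}, this number is $1$ if and only if $X$ is Euclidean or $\dim X\leq2$. So in dimension at least $3$ the conclusion of Theorem \ref{Th:intro} characterizes Euclidean norms. This gives no counterexample to the MAP, where the approximating maps are not required to be smooth.}
\end{Remark}

\begin{thebibliography}{99}

\bibitem{AGPP} R. J. Aliaga, C. Gartland, C. Petitjean, A. Proch\'azka, {\it Purely 1-unrectifiable metric spaces and locally flat Lipschitz functions}, Trans. Amer. Math. Soc. {\bf 375} (2022), 3529--3567.

\bibitem{AAB} A. Arroyo-Rabasa, A. Aussedat, G. Bouchitt\'e, {\it The Monge--Kantorovich tangent bundle to a measure}, arXiv:2609.29401.

\bibitem{BGL} B. M. Braga, C. Gartland, G. Lancien, E. Perneck\'a, P. Motakis, Th. Schlumprecht, {\it On complementation and $L$-embedding of Lipschitz-free spaces in their biduals}, arXiv:2610.18608.

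\bibitem{CK} M. C\'uth, O. F. K. Kalenda, {\it Lipschitz-free spaces over separable Banach spaces and their complementability in the bidual}, arXiv:2610.21818.

\bibitem{CKK} M. C\'uth, O. F. K. Kalenda, P. Kaplick\'y, {\it Finitely additive measures and complementability of Lipschitz-free spaces}, Israel J. Math. {\bf 230} (2019), 409--442.

\bibitem{DPL} G. Da Prato, A. Lunardi, {\it BV functions in Hilbert spaces}, arXiv preprint (2018); Math. Ann. {\bf 381} (2021).

\bibitem{DK} M. Doucha, P. L. Kaufmann, {\it Approximation properties in Lipschitz-free spaces over groups}, J. Lond. Math. Soc. {\bf 105} (2022).

\bibitem{God} G. Godefroy, {\it A survey on Lipschitz-free Banach spaces}, Comment. Math. {\bf 55} (2015), 89--118.

\bibitem{GK} G. Godefroy, N. J. Kalton, {\it Lipschitz-free Banach spaces}, Studia Math. {\bf 159} (2003), 121--141.

\bibitem{GO} G. Godefroy, N. Ozawa, {\it Free Banach spaces and the approximation properties}, Proc. Amer. Math. Soc. {\bf 142} (2014), 1681--1687.

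\bibitem{JLS} W. B. Johnson, J. Lindenstrauss, G. Schechtman, {\it Extensions of Lipschitz maps into Banach spaces}, Israel J. Math. {\bf 54} (1986), 129--138.

\bibitem{KS} M. I. Kadec, M. G. Snobar, {\it Certain functionals on the Minkowski compactum}, Mat. Zametki {\bf 10} (1971), 453--457.

\bibitem{Kak} S. Kakutani, {\it Some characterizations of Euclidean space}, Japan. J. Math. {\bf 16} (1939), 93--97.

\bibitem{Kal} N. J. Kalton, {\it Spaces of Lipschitz and H\"older functions and their applications}, Collect. Math. {\bf 55} (2004), 171--217.

\bibitem{LP} G. Lancien, E. Perneck\'a, {\it Approximation properties and Schauder decompositions in Lipschitz-free spaces}, J. Funct. Anal. {\bf 264} (2013), 2323--2334.

\bibitem{LN} J. R. Lee, A. Naor, {\it Extending Lipschitz functions via random metric partitions}, Invent. Math. {\bf 160} (2005), 59--95.

\bibitem{Nash} J. Nash, {\it The imbedding problem for Riemannian manifolds}, Ann. of Math. {\bf 63} (1956), 20--63.

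\bibitem{OAI} OpenAI, {\it A uniformly discrete counterexample to bounded approximation in Lipschitz-free spaces}, preprint (2026), github.com/openai/math.

\bibitem{PS} E. Perneck\'a, R. J. Smith, {\it The metric approximation property and Lipschitz-free spaces over subsets of $\R^N$}, J. Approx. Theory {\bf 199} (2015), 29--44.

\bibitem{ST} R. J. Smith, F. Talimdjioski, {\it Lipschitz-free spaces over manifolds and the metric approximation property}, J. Math. Anal. Appl. (2023).

\end{thebibliography}

\end{document}
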